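\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title[Manifolds with no resonances]{Asymptotically hyperbolic manifolds with no resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H^{n+1}}
\newcommand{\Sch}{\mathcal S}
\newcommand{\bR}{\mathbf R}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bM}{\mathbf M}
\newcommand{\js}{\langle s\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
In every odd dimension $n+1\geq 3$ we construct smooth, even, asymptotically hyperbolic metrics of non-constant curvature whose resolvents continue to entire functions. They are arbitrarily close to the hyperbolic metric on the ball, and agree with it to infinite order at the boundary. In particular, odd-dimensional hyperbolic space is not determined by its resonances.
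\end{abstract}

\maketitle

\section{Introduction}

This paper constructs asymptotically hyperbolic manifolds, other than hyperbolic space, which have no resonances. Let $g_0$ be the metric of $\HH$, with $n\geq 2$ even. We find real functions $\phi$, smooth on the closed ball and vanishing to infinite order at its boundary, such that
$$g=e^{2\phi}g_0$$
has non-constant curvature and $(\Delta_g-s(n-s))^{-1}$ continues to all $s\in\C$ without a pole. On a given compact set, $\phi$ can be any sufficiently small multiple of a given test function.

Resonances of asymptotically hyperbolic manifolds are defined through the meromorphic continuation of the resolvent, due to Mazzeo and Melrose \cite{MM}. Guillarmou \cite{Gui} identified the evenness condition under which the continuation reaches the whole plane, and Vasy \cite{Vasy} gave a microlocal proof with high energy estimates. When the curvature is constant near infinity, lower bounds for the number of resonances were obtained by Guillop\'e and Zworski \cite{GZ97}, Borthwick \cite{Bor}, and Borthwick, Christiansen, Hislop, and Perry \cite{BCHP}. Existence theorems for compactly supported potentials include those of S\'a Barreto and Zworski \cite{SZ} on Euclidean space and of Borthwick and Wang \cite{BW} on hyperbolic space.

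\section{Background and statement of result}

Let $X$ be the interior of a compact manifold with boundary, of dimension $n+1$. A metric $g$ on $X$ is \emph{asymptotically hyperbolic and even} if, in some collar of the boundary, $g=x^{-2}(dx^2+h(x^2))$ with $h$ a smooth family of metrics on $\partial X$. We take $\Delta_g\geq0$. By \cite{MM,Gui}, the resolvent $(\Delta_g-s(n-s))^{-1}:C_c^\infty(X)\to C^\infty(X)$ continues meromorphically from $\re s>n$ to $\C$, with poles of finite rank.

\begin{define}
The poles of this continuation are the \emph{resonances} of $g$.
\end{define}

\subsection{Previous results on the existence of resonances}

Hyperbolic space of odd dimension has no resonances. The existence problem asks whether this is the only way for an even asymptotically hyperbolic manifold to have none.

The known results point towards existence. For surfaces with hyperbolic ends and nonzero renormalized volume, the number of resonances in a disc of radius $R$ is comparable to $R^2$ \cite{GZ97}. In any dimension, a generic compactly supported perturbation of a metric which is hyperbolic near infinity has a counting function of the maximal order $n+1$ \cite{BCHP}. Both results rest on Poisson formulas, which use polynomial upper bounds on the counting function. They leave the problem open for general even metrics.

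The examples without resonances that we know of are not self-adjoint. Christiansen \cite{Chr} found complex-valued potentials with no resonances on Euclidean space, and Autin \cite{Aut} extended her method to manifolds with symmetries. J\'ez\'equel \cite{Jez} constructed a smooth hyperbolic dynamical system with a complex weight and no Ruelle resonances.

\subsection{Rapidly decaying conformal factors}

\emph{From now on $n\geq2$ is even.} We write $\Delta$ and $\nabla$ for the Laplacian and connection of $g_0$. We let $r$ be the distance from a fixed origin $o$, and $B(L)=\{r\leq L\}$. Let $\Sch$ be the space of real $\phi\in C^\infty(\HH)$ for which all the norms
$$\|\phi\|_N=\max_{j\leq N}\ \sup\ e^{Nr}|\nabla^j\phi|$$
are finite. For $\phi\in\Sch$, the metric $g=e^{2\phi}g_0$ agrees with $g_0$ to infinite order at the boundary of the ball, so it is asymptotically hyperbolic and even. We call its resonances the resonances of $\phi$.

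With $\psi=e^{(n-1)\phi/2}$, we have $\Delta_g-s(n-s)=e^{-2\phi}\psi^{-1}P_\phi(s)\psi$, where
\begin{align*}
P_\phi(s)&=\Delta-s(n-s)+Q_\phi(s),\\
Q_\phi(s)&=-\tfrac{n-1}{2}\Delta\phi+\tfrac{(n-1)^2}{4}|\nabla\phi|^2-s(n-s)(e^{2\phi}-1).
\end{align*}
So the resonances are the poles of the continuation $R_\phi(s)$ of $P_\phi(s)^{-1}$. There are none in $\re s>n$.

\subsection{Statement of result}

\begin{thm}\label{thm:main}
Let $\phi_*\in C_c^\infty(\HH)$ be real and let $N\in\mathbb N$. There is $\epsilon_0>0$ such that for every $|\epsilon|<\epsilon_0$, every compact $K\subset\HH$, and every $\delta>0$, there is $\phi\in\Sch$ with
$$\phi=\epsilon\phi_*\ \text{ on }K,\qquad \|\phi-\epsilon\phi_*\|_N<\delta,$$
for which $e^{2\phi}g_0$ has no resonances.
\end{thm}

\begin{cor}\label{cor:main}
In each odd dimension $n+1\geq3$ there is a continuum of pairwise non-isometric, even, asymptotically hyperbolic metrics on the ball which have no resonances.
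\end{cor}

We make no claim in even dimensions, where $g_0$ itself has resonances.

The function $\phi$ will be a limit of compactly supported functions. We call a real $\phi\in C_c^\infty$ \emph{admissible} if $\|\phi\|_{C^1}<\delta_0$, with $\delta_0$ the constant of Lemma~\ref{lem:high}. We call $\phi$ \emph{$\kappa$-clear} if it has no resonances in $\re s\geq-\kappa$. The inductive step is the following.

\begin{prop}\label{prop:step}
Let $\kappa\geq n+3$, and let $\phi$ be admissible and $\kappa$-clear. Given a compact set $K$ and $\delta>0$, there is an admissible $(\kappa+\frac1{16})$-clear $\phi'$ with $\phi'=\phi$ on $K$ and $\|\phi'-\phi\|_N<\delta$ for $N\leq\kappa$.
\end{prop}

Here is an outline of the proof. We perturb $\phi$ in tubes around geodesic rays, with a profile $v(t)=O(e^{-2\kappa t})$ in the arclength $t$. In a strip slightly to the left of $\re s=-\kappa$, each tube acts as a small operator plus an operator of rank one. The coefficient of the latter is essentially the Laplace transform of $v$, which can be very large in that strip even though $v$ is small. Sections~\ref{sect:high} and~\ref{sect:tubes} establish this, uniformly in $\im s$.

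We then remove the resonances in the strip in two stages. The real ones are removed in Section~\ref{sect:real}, using many tubes and an index argument. This may create many non-real resonances. Those are removed in Section~\ref{sect:complex} with a single tube, whose coefficient is found by a fixed point argument.

\subsection{Further background}

Pairings, transposes and tensor products are bilinear. We use the half-space model, with points $p=(x,y)\in\R_+\times\R^n$, in which the distance $d=d(p,p')$ satisfies
\begin{equation}\label{eq:dist}
2\cosh d=\frac{x^2+x'^2+|y-y'|^2}{xx'}.
\end{equation}
The classical hypergeometric formula for the free resolvent (see \cite{MM,GZ95}) reads
\begin{equation}\label{eq:kernel}
R_0(s;p,p')=\frac{1}{2\pi^{n/2}}\sum_{j\geq0}\frac{(n/2)_j}{j!}\,
\frac{\Gamma(s+j)}{\Gamma(s+j-\frac n2+1)}\,e^{-(s+2j)d}.
\end{equation}
As $n$ is even, the coefficients are polynomials in $s$, and $R_0$ is entire. Let $c(s)$ be the coefficient of $e^{-sd}$. It has no zeros in $\re s<1$. For a boundary point $z\in\R^n$,
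$$\lim_{p'\to z}x'^{-s}R_0(s;p,p')=c(s)\pi_z(p),\qquad
\pi_z(p)=\Big(\frac{x}{x^2+|y-z|^2}\Big)^s.$$

By \eqref{eq:kernel} and local elliptic regularity, $e^{-Mr}R_0(s)e^{-Mr}$ is compact on $L^2$ when $M>\frac n2+\max(-\re s,0)$. We have
$$R_\phi=(1+R_0Q_\phi)^{-1}R_0,\qquad (1+R_0Q_\phi)^{-1}=1-R_\phi Q_\phi .$$
Thus $s$ is a resonance exactly when $1+R_0(s)Q_\phi(s)$ has a kernel in $e^{Mr}L^2$.

The part of $Q_\phi$ which is linear in $\phi$ is $\mathcal L_s\phi$, where $\mathcal L_s=-\frac{n-1}2\Delta-2s(n-s)$. It satisfies
\begin{equation}\label{eq:beta}
\mathcal L_sx^{2s}=\beta(s)x^{2s},\qquad \beta(s)=-ns(n+1-2s),
\end{equation}
and $\beta$ has no zeros in $\re s<0$.

Lastly, we recall how poles of finite rank behave under perturbation. The \emph{multiplicity} $m$ of a pole $s_0$ of a family $R(s)$ is the dimension of the space of polar parts at $s_0$ of $R(s)f(s)$, with $f$ holomorphic. The pole is \emph{simple} if $m=1$, that is, if it has first order and a residue of rank one. On that space let $\mathsf M$ be multiplication by $s$ and let $\mathsf C$ be the residue, and let $\mathsf Bf$ be the polar part of $R(s)f$. Then $R=H+\mathsf C(s-\mathsf M)^{-1}\mathsf B$ with $H$ holomorphic near $s_0$. If $V(s)$ is holomorphic and small, solving $u=R(f-Vu)$ gives
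\begin{equation}\label{eq:feedback}
\begin{gathered}
(1+RV)^{-1}R=(1+HV)^{-1}\big(H+\mathsf C\,\mathsf N^{-1}\mathsf B(1+VH)^{-1}\big),\\
\mathsf N=s-\mathsf M+\mathsf BV(1+HV)^{-1}\mathsf C .
\end{gathered}
\end{equation}
The function $\det\mathsf N$ has $m$ zeros near $s_0$. Each pole of the perturbed family near $s_0$ is one of these zeros, and its multiplicity is at most the order of the zero.

\section{High energy argument}\label{sect:high}

In this section we prove a non-trapping estimate for perturbations whose support may grow like the logarithm of the frequency. It is important that the constant $C$ below does not depend on $A$.

\begin{lem}\label{lem:high}
There is $\delta_0>0$ with the following property. Let $\sigma>0$, and let $\mathcal F$ be a family of real functions in $C_c^\infty$, bounded in every $C^j(\HH)$, with $C^1$ norms at most $\delta_0$. There is $C$ such that, for each $A$, the following holds when $|\re s|\leq\sigma$ and $\Lambda=|\im s|$ is large enough.

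Let $1\leq L_0\leq L\leq A\log\Lambda$, let $\phi\in\mathcal F$ and $f_1\in L^2$ be supported in $B(L)$, and let $u=R_0(s)f_1$. If $f=P_\phi(s)u$ is supported in $B(L_0)$, then
$$\|u\|_{L^2(B(L_0))}\leq e^{CL_0}\|f\|_{L^2}.$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:high}]
By complex conjugation we may take $\im s=-\Lambda$. With $h=1/\Lambda$, the semiclassical operator $h^2P_\phi(s)$ has the real principal symbol $|\xi|^2-e^{2\phi}$, and its lower order terms are uniformly bounded.

Along a unit speed geodesic of $g_0$ we have $(\cosh r)''=\cosh r$. Hence $q=(\log\cosh r)'=r'\tanh r$ satisfies $q'=1-q^2$. Both $r$ and $q$ are uniformly Lipschitz on $S^*\HH$. Call $\nu'\in S^*\HH$ a \emph{predecessor} of $\nu$ if $r(\nu')$ and $q(\nu')$ are within $\frac1{10}$ of the values of $r$ and $q$ at the time $-4$ image of $\nu$. Then $|r(\nu')-r(\nu)|\leq5$, and
\begin{itemize}
\item if $q(\nu')>\frac12$, then $r(\nu')\leq r(\nu)-1$;
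\item if $q(\nu)\leq\frac12$, then $q(\nu')\leq-\frac12$;
\item if $q(\nu)\leq-\frac12$, then $r(\nu')\geq r(\nu)+1$.
\end{itemize}

Fix a unit covector $\nu_0$ at $o$. Fix a semiclassical pseudodifferential operator $\mathcal A$, with kernel supported in $B(1)\times B(1)$, which is elliptic at $\nu_0$ and microsupported in a small neighborhood of $\nu_0$. For an isometry $\gamma$, let $\mu(\gamma)=\|\mathcal A\gamma^*u\|$, and let $D_\gamma$ be the ball of radius $6$ about $\gamma o$.

If $\delta_0$ is small, bicharacteristics of length at most $5$ stay close to geodesics. The elliptic estimate and propagation of singularities \cite[Theorems E.33 and E.47]{DZ}, applied to $\gamma^*u$, then give
\begin{equation}\label{eq:onestep}
\mu(\gamma)\leq C\sup_{\gamma'}\mu(\gamma')+C\|f\|_{L^2(D_\gamma)}+C_Nh^N\|u\|_{L^2(D_\gamma)}
\end{equation}
for every $N$, where $\gamma'\nu_0$ runs over the predecessors of $\gamma\nu_0$. The constants are uniform in $\gamma$ and $\phi$, because the functions $\gamma^*\phi$ are bounded in $C^\infty(B(6))$ and one escape function serves for all of them. Likewise, the elliptic estimate bounds the $L^2$ norm of $u$ on a unit ball by $C\sup\mu(\gamma)$, taken over $\gamma o$ in the concentric ball of radius $2$, with errors of the same form.

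Call $\nu$ \emph{terminal} if $q(\nu)\leq-\frac12$ and $L+3\leq r(\nu)\leq L+13$. Let $\gamma\nu_0$ be terminal and $p'\in B(L)$. Near $\gamma o$, the kernel \eqref{eq:kernel} is $e^{id(\cdot,p')/h}$ times an amplitude whose derivatives are all $O(\Lambda^Ce^{CL})$. By convexity of $\cosh r$, the differential of this phase has $q>0$. Non-stationary phase therefore gives
$$\mu(\gamma)\leq C_Nh^Ne^{CL}\|f_1\|.$$

Let $1\leq L'\leq L+1$. By the three properties above, every chain of predecessors starting over $B(L'+2)$ reaches a terminal covector within $2L+10$ steps, and stays over $B(L+13)$ until then. Only its first $L'+L_0+12$ members can come within distance $6$ of $B(L_0)$. Iterating \eqref{eq:onestep}, and covering $B(L')$ by $e^{CL'}$ unit balls, we obtain
\begin{equation}\label{eq:iterated}
\|u\|_{L^2(B(L'))}\leq e^{C(L'+L_0)}\|f\|+C_Nh^Ne^{CL}U,\qquad U=\|u\|_{L^2(B(L+20))}+\|f_1\|.
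\end{equation}
Since $f_1=f-Q_\phi u$, and \eqref{eq:kernel} controls $u$ outside $B(L+1)$, we have $U\leq\Lambda^Ce^{CL}(\|u\|_{L^2(B(L+1))}+\|f\|)$. Recall that $e^L\leq\Lambda^A$, and take $N$ large depending on $A$. Then \eqref{eq:iterated} with $L'=L+1$ gives $U\leq\Lambda^{C}e^{CL}\|f\|$. Now \eqref{eq:iterated} with $L'=L_0$ proves the lemma.
\end{proof}

Taking $f=0$, we see that an admissible $\phi$ has only finitely many resonances in each half-plane $\re s\geq-\sigma$. Moreover, for real $\phi_1\in C_c^\infty$ and small $\epsilon$, the resonances of $\phi+\epsilon\phi_1$ in that half-plane stay in a fixed compact set. Hence they are close to resonances of $\phi$ in that half-plane. Taking $\phi=0$, we see that the restriction of $R_0(s)$ to a fixed ball is bounded on $L^2$, uniformly in vertical strips.

\section{Perturbations in tubes}\label{sect:tubes}

In this section we isolate the finite rank part of a perturbation supported near finitely many geodesic rays. Fix $\kappa\geq n+2$, an admissible $\phi$, a closed ball $K\supset\supp\phi$, and a finite set $Y=\{z_1,\dots,z_m\}\subset\R^n$. After a dilation of the half-space, we may assume that $K\subset\{x\geq10\}$ and that $|z_i-z_j|\geq10$ for $i\neq j$. The tubes are
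$$\mathcal T_i=\{x\leq1,\ |y-z_i|\leq x\},\qquad \mathcal T=\textstyle\bigcup_i\mathcal T_i.$$
On $\mathcal T_i$ we use the coordinates $t=-\log x$ and $\omega=(y-z_i)/x$. The volume form is $dt\,d\omega$, translations in $t$ are isometries, and $r-t$ is bounded. We work in the strip
$$\Sigma=\{-\kappa-\tfrac14\leq\re s\leq n\}.$$

Let $\mathcal H=L^2(K)\oplus\C^m\oplus L^2(\mathcal T)$. Define $J=J(s):\mathcal H\to L^2_{\rm loc}(K\cup\mathcal T)$ by
$$J(u_0,\alpha,u_1)=u_0\ \text{ on }K,\qquad
J(u_0,\alpha,u_1)=\alpha_ix^s+e^{(\kappa-1/2)t}u_1\ \text{ on }\mathcal T_i.$$
On $L^2(K)\oplus\C^m$ define
\begin{equation}\label{eq:G}
G(s)=\begin{pmatrix}R_0(s)&b\\ b^t&\rho_0\end{pmatrix},\qquad
b\alpha=c(s)\sum_i\alpha_i\pi_{z_i},
\end{equation}
where $(\rho_0)_{ij}=c(s)|z_i-z_j|^{-2s}$ for $i\neq j$ and $(\rho_0)_{ii}=0$.

\begin{lem}\label{lem:factor}
There is a holomorphic family $\bR(s)$, $s\in\Sigma$, of compact symmetric operators on $\mathcal H$ such that $R_0=J\bR J^t$ on $K\cup\mathcal T$ and $\|\bR(s)\|\leq C\js^C$. It satisfies $\bR(\bar s)=\overline{\bR(s)}$, and its compression to $L^2(K)\oplus\C^m$ is $G(s)$.
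\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
Implied constants in this proof are polynomially bounded in $s$. Put $k=-\re s$ and $a=\kappa-\frac34$, so that $\max(k-1,-k,0)\leq a$. Note that $e^{at}\in e^{(\kappa-1/2)t}L^2(\mathcal T)$.

On $\mathcal T_i\times K$, and on $\mathcal T_i\times\mathcal T_j$ for $i\neq j$, formulas \eqref{eq:dist} and \eqref{eq:kernel} give $R_0=(xx')^sF(p,p')$ with $F$ smooth up to the boundary. In the first case $F=F(z_i,p')+O(x)$. In the second,
$$F=F(z_i,z_j)+\big(F(p,z_j)-F(z_i,z_j)\big)+\big(F(z_i,p')-F(z_i,z_j)\big)+O(xx').$$
Since $|x^{s+1}|\leq e^{at}$, these expansions define Hilbert--Schmidt blocks of $\bR$.

On $\mathcal T_i\times\mathcal T_i$, write
$$R_0=c(s)\big(x^s\otimes\pi_{z_i}+\pi_{z_i}\otimes x^s\big)+S .$$
Here $\pi_{z_i}=O(e^{-kt})=O(e^{at})$. For $t\geq t'+1$, the numerator in \eqref{eq:dist} equals $(x'^2+|y'-z_i|^2)(1+O(e^{t'-t}))$, and the last factor is bounded below. So
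$$R_0=c(s)x^s\pi_{z_i}(p')+O(e^{(k-1)(t-t')}).$$
Hence $S=O(e^{a|t-t'|})$ for $|t-t'|\geq1$, which again gives a Hilbert--Schmidt block. Near the diagonal, cut the tube into slabs of unit length in $t$. Between nearby slabs $S$ is compact, with norm independent of the position by translation invariance. After division by the weights, the sum of these pieces converges in norm. Finally, the block on $K\times K$ is $R_0$.
\end{proof}

Fix a real $\chi\in C_c^\infty(\{|\omega|<1\})$ with integral $1$. For $v=(v_1,\dots,v_m)$, let $\phi_v$ be $v_i(t)\chi(\omega)$ on $\mathcal T_i$ and zero elsewhere. Given constants $C_j$, we say that $v$ has \emph{size $\eta$} if it is real, is supported in $t\geq1$, and satisfies
$$|\partial_t^jv|\leq\eta\,C_j\,e^{-2\kappa t}\qquad\text{for all }j.$$
Then $\|\phi_v\|_N=O(\eta)$ for $N\leq2\kappa$. Let $v^L=\chi_0(t-L)v$, where $\chi_0$ is smooth, equals $1$ on $(-\infty,0]$, and vanishes on $[1,\infty)$. After enlarging the $C_j$, the $v^L$ also have size $\eta$. We always take $\eta$ so small that the functions $\phi+\phi_{v^L}$ are admissible.

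As the supports are disjoint, $Q_{\phi+\phi_v}=Q_\phi+Q_{\phi_v}$. The $\C^m\times\C^m$ block of $J^tQ_{\phi+\phi_v}J$ is diagonal. By \eqref{eq:beta}, its entries are
\begin{equation}\label{eq:corner}
A_i(s;v)=\int_{\mathcal T_i}Q_{\phi_v}x^{2s}=\beta(s)\hat v_i(s)+A_i'(s;v),
\qquad \hat v_i(s)=\int v_i(t)e^{-2st}dt.
\end{equation}
Here $A'$ comes from the nonlinear terms of $Q_{\phi_v}$, which decay like $e^{-4\kappa t}$. It is holomorphic on $\Sigma$, and integration by parts in $t$ shows that $A'=O(\eta^2\js^{-\infty})$. By contrast, the size of $v$ controls $\hat v$ only for $\re s>-\kappa$.

For $A\in\C^m$, let $\bQ(v,A)$ denote $J^tQ_{\phi+\phi_v}J$ with this block replaced by $\operatorname{diag}A$. Its other blocks are given by $Q_\phi$, by $Q_{\phi_v}e^{(2\kappa-1)t}$, and by $Q_{\phi_v}x^se^{(\kappa-1/2)t}$. The last two functions are $O(\eta\js^2e^{-t/4})$ on $\Sigma$. So $\bQ(v,A)$ is defined on $\Sigma$ for every $v$ of size $\eta$, and
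\begin{equation}\label{eq:Qbounds}
\|\bQ(v,A)-\bQ(0,A)\|\leq C\eta\js^2,\qquad
\|\bQ(v,A)-\bQ(v^L,A)\|\leq C\js^2e^{-L/4}.
\end{equation}

When the integral \eqref{eq:corner} converges, we write $\bQ(v)=\bQ(v,A(s;v))$. \emph{If $v$ has compact support and $1+\bR\bQ(v)$ is invertible at $s$, then $s$ is not a resonance of $\phi+\phi_v$.} Indeed, a nonzero solution of $u=-R_0Q_{\phi+\phi_v}u$ gives the nonzero element $\bR J^tQ_{\phi+\phi_v}u$ of its kernel.

The factor $\js^2$ in \eqref{eq:Qbounds} prevents the use of a Neumann series at high frequency. The next lemma takes its place.

\begin{lem}\label{lem:reduced}
Given constants $C_N'$, there are $C$ and $\Lambda_0$ such that
$$\|(1+\bR\bQ(v,A))^{-1}\|\leq|\im s|^C$$
whenever $s\in\Sigma$, $|\im s|\geq\Lambda_0$, $v$ has size $\eta$, and $|A|\leq C_N'\js^{-N}$ for all $N$. The same $C$ and $\Lambda_0$ serve for all smaller $\eta$.
\end{lem}

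\begin{proof}[Proof of Lemma~\ref{lem:reduced}]
Let $\Lambda=|\im s|$ and $L=\ell\log\Lambda$. Integration by parts gives $\widehat{v^L}(s)=O(\Lambda^{-N}e^{L})$ for all $N$. So $A(s;v^L)=O(\Lambda^{-\infty})$ for fixed $\ell$. By \eqref{eq:Qbounds} there is $C_1$, independent of $\ell$, such that for large $\Lambda$
\begin{equation}\label{eq:tail}
\|\bR\,(\bQ(v,A)-\bQ(v^L))\|\leq\Lambda^{C_1-\ell/4}.
\end{equation}
Put $\ell_0=4C_1+4$ and $L_0=\ell_0\log\Lambda$, and let $\ell\geq\ell_0$. Write $\bQ(v^L)=\bQ_0+\bQ_1$ with $\bQ_0=\bQ(v^{L_0})$. Then $\|\bR\bQ_1\|\leq\frac12$ for large $\Lambda$.

Suppose that $(1+\bR\bQ(v^L))\xi=\zeta$. Set $\xi_1=(1+\bR\bQ_1)^{-1}\zeta$ and $\xi_2=\xi-\xi_1$, so that
$$(1+\bR\bQ(v^L))\xi_2=-\bR\bQ_0\xi_1 .$$
Let $Q^L$ denote the potential of $\phi+\phi_{v^L}$. The function $u=J\xi_2$ satisfies $u=R_0(f-Q^Lu)$ with $f=-Q^{L_0}J\xi_1$, and this formula extends $u$ to $\HH$. The source $f$ is supported in $B(L_0+C)$. So Lemma~\ref{lem:high} bounds $u$ on that ball by $\|\zeta\|$ times a power of $\Lambda$ which is independent of $\ell$. The same is then true of $\bQ_0\xi_2=J^tQ^{L_0}u$, and of
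$$\xi_2=-(1+\bR\bQ_1)^{-1}\bR\bQ_0(\xi_1+\xi_2).$$
As $\bR$ is compact, $1+\bR\bQ(v^L)$ is invertible, and its inverse has norm at most $\Lambda^{C_2}$ with $C_2$ independent of $\ell$. We now fix $\ell\geq\ell_0+4C_2$ and use \eqref{eq:tail}.
\end{proof}

\begin{lem}\label{lem:stable}
Suppose that $\phi$ is $\kappa$-clear. If $\eta$ is small enough, then $\phi+\phi_v$ is $(\kappa-\frac1{32})$-clear for every compactly supported $v$ of size $\eta$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
For $-\kappa+\frac1{32}\leq\re s\leq n$ we have $A(s;v)=O(\eta\js^{-\infty})$. So Lemma~\ref{lem:reduced} covers $|\im s|\geq\Lambda_0$. On the remaining compact set, $1+\bR\bQ(0,0)$ is invertible, being block triangular with diagonal blocks $1+R_0Q_\phi$ and $1$. Moreover $\bQ(v)-\bQ(0,0)=O(\eta)$ there.
\end{proof}

\section{Real resonances argument}\label{sect:real}

In this section we remove the real resonances from the next strip. They need separate treatment because $\phi$ has to remain real.

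\begin{lem}\label{lem:real}
Let $\kappa\geq n+2$, and let $\phi$ be admissible and $\kappa$-clear. Given a compact set $K$ and $\delta>0$, there is an admissible $\phi'$, with $\phi'=\phi$ on $K$ and $\|\phi'-\phi\|_N<\delta$ for $N\leq2\kappa$, which is $(\kappa-\frac1{32})$-clear and has no resonances in $[-\kappa-\frac14,\infty)$.
\end{lem}

We enlarge $K$ to a ball containing $\supp\phi$. We first solve a model problem, in which each tube is replaced by a real weight at its endpoint. Vectors $w\in\R^m$ are identified with diagonal matrices. Formula \eqref{eq:G} makes sense for any finite $Y$, and the dilation made in Section~\ref{sect:tubes} only rescales the weights.

\begin{prop}\label{prop:weights}
Let $I=[-\kappa-\frac14,-1]$. There are a finite set $Y$ and a continuous $w:I\to\R^m$, vanishing in a neighborhood of $[-\kappa,-1]$, such that $1+G(s)(Q_\phi(s)\oplus w(s))$ is invertible for all $s\in I$.
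\end{prop}

The idea is that large weights at many points impose a Dirichlet condition at infinity. This turns $R_0(s)$ into the $L^2$ resolvent $R_0(n-s)$, as the following lemma shows.

\begin{lem}\label{lem:screen}
For each real $s<0$, there are finite sets $Y$ for which $\rho_0$ is invertible and $R_0(s)-b\rho_0^{-1}b^t$ is arbitrarily close to $R_0(n-s)$ in the operator norm on $L^2(K)$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:screen}]
We pass to the ball model, with $x$ a radial boundary defining function. This rescales the coordinates of $\C^m$ and leaves $b\rho_0^{-1}b^t$ unchanged. The kernel $\rho_0(z,z')$ becomes a nonzero multiple of $|z-z'|^{-2s}$ on $S^n\times S^n$. For measures on $S^n$, set $[\mu,\mu']=\iint\rho_0\,d\mu\,d\mu'$.

For $h\in C(S^n)$, the normalized Poisson integral $\mathcal Ph$ with exponent $n-s$ solves $P_0(s)u=0$, and $x^{-s}u$ has boundary value $h$. It is the only such solution. Indeed, since $-s(n-s)>0$, the maximum principle bounds any solution which is $o(x^s)$ by $\epsilon\mathcal P1$, for every $\epsilon>0$.

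For $f\in L^2(K)$, let $\mu_f=\mathcal P^tf$, a smooth density on $S^n$. Applying the uniqueness statement first to $c(s)\pi_z$ and then to $(R_0(s)-R_0(n-s))f'$, we find
\begin{equation}\label{eq:functional}
c(s)\langle\pi_z,f\rangle=[\delta_z,\mu_f],\qquad
\langle(R_0(s)-R_0(n-s))f',f\rangle=[\mu_{f'},\mu_f].
\end{equation}

By the Funk--Hecke formula, the eigenvalue $\lambda_l$ of $\rho_0$ on spherical harmonics of degree $l$ is a fixed multiple of $(s)_l/\Gamma(l+n-s)$. So for large $l$ the $\lambda_l$ all have one sign, or all vanish. Let $\mathcal K$ be the Hilbert space obtained from the seminorm $(\sum_l|\lambda_l|\|\mu_l\|^2)^{1/2}$, where $\mu_l$ is the component of degree $l$. The kernel of its inner product is $\pm\rho_0$ plus a smooth kernel, so it is continuous. Hence the $\delta_z$ belong to $\mathcal K$, depend continuously on $z$, and span a dense subspace. The map $f\mapsto\mu_f$ is compact. The form $[\cdot,\cdot]$ is represented by an involution $\mathcal J$ which is $\pm1$ plus an operator of finite rank.

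Choose increasing finite sets $Y$ such that the $\delta_z$, $z\in Y$, are independent in $\mathcal K$ and the orthogonal projections $\Pi_Y$ onto their spans tend strongly to $1$. Then $\Pi_Y\mathcal J\Pi_Y$ is eventually invertible on the range of $\Pi_Y$, and the inverses tend strongly to $\mathcal J$. By \eqref{eq:functional} and compactness, $b\rho_0^{-1}b^t$ tends in norm to $R_0(s)-R_0(n-s)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
We begin by defining an index. Let $G$ be compact and $V$ bounded, both self-adjoint, with $1+GV$ invertible. Let $\iota(G,V)$ be the spectral flow (see \cite{Phi}) of
$$\begin{pmatrix}\tau G&1\\1&-V\end{pmatrix},\qquad 0\leq\tau\leq1.$$
This is a path of self-adjoint Fredholm operators with invertible endpoints. By homotopy invariance, $\iota$ is locally constant. Also $\iota(G,0)=0$.

Call $w\in\R^m$ \emph{good} at $s$ if $1+G(s)(Q_\phi(s)\oplus w)$ is invertible and the corresponding index is zero. Adding points to $Y$ with zero weight does not affect this property. Indeed, the new rows and columns of $G$ can be deformed to zero without affecting invertibility.

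\emph{Step 1: good weights exist at every $s\in I$.} For $s\geq-\kappa$, the weight $0$ is good. To see this, take $Y$ empty, move $s$ along the real axis to $n+1$, and then deform $\phi$ linearly to $0$. No resonance is met on the way.

Now fix any $s\in I$. Since $Q_{\epsilon\phi}(s)=Q_{\epsilon\phi}(n-s)$, the operator $1+R_0(n-s)Q_{\epsilon\phi}(s)$ is invertible for $0\leq\epsilon\leq1$. Choose $Y$ by Lemma~\ref{lem:screen}. If all $|w_i|$ are large enough, then $1+\rho_0w$ is invertible, and so is
$$1+\big(R_0(s)-b(w^{-1}+\rho_0)^{-1}b^t\big)Q_{\epsilon\phi}(s),\qquad 0\leq\epsilon\leq1.$$
The latter is the Schur complement of $1+\rho_0w$ in $1+G(Q_{\epsilon\phi}\oplus w)$. Hence $\iota(G,Q_\phi\oplus w)=\iota(G,0\oplus w)$.

The function $\det(1+\rho_0w)$ is affine in each $w_i$. So, starting from $w=0$, we can move each coordinate in turn to an arbitrarily large absolute value without meeting a zero. The resulting $w$ is good.

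Goodness is an open condition in $s$. We can therefore cover $I$ by finitely many relatively open intervals, each carrying a constant good weight, with a common set $Y$. We take one of them to contain $[-\kappa,-1]$ and to carry the weight $0$.

\emph{Step 2: enlarging $Y$.} Let $T=Q_\phi-Q_\phi R_\phi Q_\phi$. If $s$ is not a resonance, $1+G(Q_\phi\oplus w)$ is invertible exactly when $1+\rho w$ is, where $\rho$ is the restriction to $Y\times Y$ of
$$\rho(z,z')=c(s)|z-z'|^{-2s}-c(s)^2\langle\pi_z,T\pi_{z'}\rangle .$$
Fix $s\in I$ which is neither an integer nor a resonance. The second term is real analytic. So a nontrivial combination $\sum_j\alpha_j\rho(\cdot,z_j)$ is singular at some point of $Y$ and analytic on the connected set $\R^n\setminus Y$. Its zero set is thus nowhere dense.

Add to $Y$ a point $z_*$ with $\rho(z_*,z_j)\neq0$ for all previous points $z_j$. If the matrix $\rho$ now has a null vector $\alpha$, add a point $z$ with $\sum_j\alpha_j\rho(z,z_j)\neq0$ and $\rho(z,z_*)\neq0$. This lowers the nullity by one. After finitely many additions $\rho$ is invertible. It is also irreducible, meaning that the graph of its nonzero off-diagonal entries is connected. By meromorphy, both properties hold for all but finitely many $s\in I$.

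\emph{Step 3: at such $s$, any two good weights are joined by a path of good weights.} The matrix $\Theta=\rho^{-1}$ is also irreducible, and invertibility now means $\det(\Theta+w)\neq0$. As in Step~1, any such $w$ can be joined to the region where all $|w_i|>\|\Theta\|$. This region has one convex component for each choice of signs, and on it the determinant has the sign of $\prod_iw_i$.

Moving a single $w_i$ from one sign to the other therefore meets exactly one zero of the determinant. As this is a monotone perturbation of rank one, $\iota$ changes by one, in a direction independent of $i$. So all good weights in the region have the same number of negative coordinates.

It remains to exchange opposite signs of $w_i$ and $w_j$ when $\Theta_{ij}\neq0$. Make the other coordinates so large that the Schur complement $\Theta'$ on $\{i,j\}$ has $\Theta'_{ij}\neq0$. The set
$$\{(w_i,w_j):(w_i+\Theta'_{ii})(w_j+\Theta'_{jj})<(\Theta'_{ij})^2\}$$
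is connected and contains all large pairs of opposite signs. This gives the exchange. Since the graph is connected, such exchanges produce every arrangement of signs.

To finish, choose points $s<-\kappa$ in the overlaps of consecutive intervals of Step~1, avoiding the finite exceptional set. At each of them join the two constant weights by Step~3. Each path remains good for nearby $s$, so we can let $w(s)$ traverse it in a short interval.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:real}]
Take $Y$ and $w$ from Proposition~\ref{prop:weights}. Fix a nonzero $\theta\geq0$ in $C_c^\infty((1,2))$. For a real polynomial $p_i(\zeta)=\sum_lp_{il}\zeta^l$, let
$$v_i(t)=\sum_lp_{il}e^{-2\kappa l}\theta(t-l),\qquad\text{so that}\qquad
\hat v_i(s)=\hat\theta(s)\,p_i\big(e^{-2(s+\kappa)}\big).$$
In the variable $\zeta=e^{-2(s+\kappa)}$, the function $w_i/(\beta\hat\theta)$ is continuous on a real interval and vanishes for $\zeta\leq\zeta_0$, for some $\zeta_0>1$. Extend it by zero to the disc $|\zeta|\leq\zeta_0$. The union of the disc and the interval has connected complement. By Mergelyan's theorem, the extension is a uniform limit of polynomials $p_i$, which we may take to be real. By Cauchy's inequalities, $\max_l|p_{il}|\to0$ along this sequence.

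We thus obtain compactly supported $v$, of size tending to zero, with $A(s;v)\to w(s)$ uniformly on $I$. By \eqref{eq:Qbounds}, $1+\bR\bQ(v)$ converges uniformly on $I$ to $1+\bR\bQ(0,w)$. The limit is block triangular with diagonal blocks $1+G(Q_\phi\oplus w)$ and $1$, so it is invertible. Together with Lemma~\ref{lem:stable}, this shows that $\phi'=\phi+\phi_v$ eventually has the required properties.
\end{proof}

\section{Non-real resonances argument}\label{sect:complex}

In this section we remove the remaining resonances from the strip, and then complete the proof of Theorem~\ref{thm:main}.

\begin{lem}\label{lem:complex}
Let $\kappa\geq n+2$, and let $\phi$ be admissible and $\kappa$-clear, with no resonances in $[-\kappa-\frac14,\infty)$. Given a compact set $K$ and $\delta>0$, there is an admissible $(\kappa+\frac18)$-clear $\phi'$ with $\phi'=\phi$ on $K$ and $\|\phi'-\phi\|_N<\delta$ for $N\leq2\kappa$.
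\end{lem}

We first make the resonances simple. The next lemma is a version for conformal factors of the generic simplicity theorem of Klopp and Zworski \cite{KZ}.

\begin{lem}\label{lem:simple}
Let $\phi$ be admissible, and let $s_0$ be a resonance of multiplicity $m$ with $\re s_0<0$.
\begin{enumerate}
\item If $u=-R_0(s_0)Q_\phi u$ and $u\neq0$, then the boundary value of $x^{-s_0}u$ is real analytic and not identically zero.
\item If $m\geq2$, there are a real $\phi_1\in C_c^\infty$, supported outside any given compact set, and arbitrarily small real $\epsilon$, such that all resonances of $\phi+\epsilon\phi_1$ near $s_0$ have multiplicity less than $m$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:simple}]
The boundary value is $-c(s_0)\langle\pi_z,Q_\phi u\rangle$, which is analytic in $z$. In the ball model, $x^{-s_0}u$ is smooth up to the boundary. The equation forces the exponent of the first nonzero term in the expansion of $u$ to be $s_0$ or $n-s_0$. So if the boundary value vanishes, then $u\in L^2$. Since $s_0(n-s_0)\notin[0,\infty)$, this gives $u=0$ and proves (1).

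For (2), let $\phi_1$ be supported outside a large ball containing $\supp\phi$. Apply \eqref{eq:feedback} to $R=R_\phi$ and $V=Q_{\epsilon\phi_1}=\epsilon\mathcal L_s\phi_1+O(\epsilon^2)$. Suppose that (2) fails. Then for each $\phi_1$ and small $\epsilon$, $\det\mathsf N$ has a single zero $s(\epsilon)$, of order $m$. It is analytic in $\epsilon$, being the mean of the zeros. Let $R^{\rm pol}$ be the polar part of $R_\phi$, and let $\tilde V=V(1+HV)^{-1}$. On a small circle about $s_0$, modulo functions holomorphic inside it,
\begin{equation}\label{eq:logdet}
m\log\frac{s-s(\epsilon)}{s-s_0}\equiv
\tr(\tilde VR^{\rm pol})-\tfrac12\tr\big((\tilde VR^{\rm pol})^2\big)+O(\epsilon^3).
\end{equation}

Let $(s-s_0)^{-k}\Pi$ be the leading term of $R^{\rm pol}$, and let $V_1=\mathcal L_{s_0}\phi_1$. If $k\geq2$, the coefficient of $\epsilon^2(s-s_0)^{-2k}$ in \eqref{eq:logdet} gives $\tr((V_1\Pi)^2)=0$. If $k=1$, we get $\tr(V_1\Pi)=-ms'(0)$ and $\tr((V_1\Pi)^2)=ms'(0)^2$. The kernel of $\Pi$ is symmetric. Define, in the two cases respectively,
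$$F(p,p')=\Pi(p,p')^2,\qquad F(p,p')=m\,\Pi(p,p')^2-\Pi(p,p)\Pi(p',p').$$
Polarizing in $\phi_1$, we find that $(\mathcal L_{s_0}\otimes\mathcal L_{s_0})F=0$ when $p$ and $p'$ are near the boundary.

The range of $\Pi$ is finite dimensional and consists of functions as in (1). So $(xx')^{-s_0}\Pi$ is smooth up to the boundary, and its boundary value $\Pi_\partial$ is not identically zero. Since $\beta(s_0)\neq0$, \eqref{eq:beta} shows that the boundary value of $(xx')^{-2s_0}F$ vanishes. This is impossible if $k\geq2$. If $k=1$, it says that $m\,\Pi_\partial(z,z')^2=\Pi_\partial(z,z)\Pi_\partial(z',z')$. Then $\Pi_\partial$ is nonzero at some point of the diagonal, and evaluating there gives $m=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complex}]
We apply Lemma~\ref{lem:simple}(2) repeatedly. By \eqref{eq:feedback} and the remarks after Lemma~\ref{lem:high}, each application preserves our hypotheses and lowers the sum of $m-1$ over the resonances in $\re s\geq-\kappa-\frac14$. So we may assume that these are all simple. The residues then have the form $u\otimes u$, with $u$ as in Lemma~\ref{lem:simple}(1). Choose $z\in\R^n$ at which none of their boundary values vanishes. We use Section~\ref{sect:tubes} with $Y=\{z\}$.

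Choose $\kappa+\frac18<\kappa_1<\kappa_2<\kappa+\frac14$ so that there are no resonances with $-\kappa_2\leq\re s\leq-\kappa_1$. Let
$$S=\{-\kappa_2<\re s<-\kappa+1\},\qquad W=\{-\kappa<\re s<-\kappa+1\}.$$
Let $s_1,\dots,s_l$ be the resonances in $S$. They satisfy $-\kappa_1<\re s_i<-\kappa$ and form non-real conjugate pairs. If $l=0$ we are done. With $T=Q_\phi-Q_\phi R_\phi Q_\phi$ acting on $L^2(K)$, put
$$\bM_0=(1+\bR\bQ(0,0))^{-1}\bR=\bR-\bR T\bR .$$
Its poles in $\overline S$ are the $s_i$, and they are simple. By the choice of $z$, the $\C\times\C$ entry of each residue is nonzero.

\emph{Step 1: separating the large coefficient.} Let $\mathcal W$ be the set of holomorphic functions $w$ on $W$ with
$$w(\bar s)=\overline{w(s)},\qquad |w(s)|\leq\eta\,|e^{s^2/2}|.$$
It is convex, and compact in the topology of locally uniform convergence. For $w\in\mathcal W$, define
$$v^\sharp(t)=\frac1{\pi i}\int_{\re s=\sigma}e^{2st}\,\frac{w(s)}{\beta(s)}\,ds,\qquad -\kappa<\sigma<-\kappa+1 .$$
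This function is real, its transform $\widehat{v^\sharp}$ is $w/\beta$, and $|\partial_t^jv^\sharp|\leq C_j\eta e^{2\sigma t}$ uniformly in $\sigma$. Write $v^\sharp=v^-+v$ with $v^-=\chi_0(t-1)v^\sharp$. Then $v$ has size $\eta$, for suitable constants $C_j$.

The function $A^\flat=A'(\cdot\,;v)-\beta\,\widehat{v^-}$ is holomorphic on $S$, and by \eqref{eq:corner}
\begin{equation}\label{eq:split}
A(s;v)=w(s)+A^\flat(s)\qquad\text{on }W.
\end{equation}
Moreover $A^\flat=O(\eta\js^{-\infty})$ on $S$. This follows from its definition for $\re s\leq-\kappa+\frac12$, and from \eqref{eq:split} for $\re s\geq-\kappa+\frac12$.

Let $\bM^\flat=(1+\bR\bQ(v,A^\flat))^{-1}\bR$, and let $\rho$ be its $\C\times\C$ entry. By Lemma~\ref{lem:reduced}, $\bM^\flat$ is holomorphic and polynomially bounded for $|\im s|\geq\Lambda_0$, uniformly in $w$. On the rest of $S$, it equals $(1+\bM_0V)^{-1}\bM_0$ with $V=O(\eta)$. By \eqref{eq:feedback}, for small $\eta$ its only poles in $S$ are simple poles $s_i(w)$ near the $s_i$. Set
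$$Z(s)=\prod_i(s-s_i(w)),\qquad F=Z\rho .$$
Then $F$ is holomorphic on $S$ and polynomially bounded, uniformly in $w$. On compact sets it is within $O(\eta)$ of the function $F_0$ which belongs to $w=0$, and $F_0(s_i)\neq0$.

\emph{Step 2: the coefficient we want.} Join each $s_i$ to a point $\tau_i$ with $-\kappa_2<\re\tau_i<-\kappa_1$, by an arc in $S\cap\{\re s<-\kappa\}$ which avoids the zeros of $F_0$. Use conjugate arcs for conjugate resonances; this is possible because no $s_i$ is real. Let $\gamma_i$ be this arc, preceded by the segment from $s_i(w)$ to $s_i$.

We now fix $\eta$ so small that, for all $w\in\mathcal W$, the $\gamma_i$ lie in a half-plane $\re s\leq-\kappa-\delta_1$ with $\delta_1>0$, and $|F|$ is bounded below on them. We also require that Lemma~\ref{lem:stable} apply to all the $v^L$, and that $\|\phi_{v^L}\|_N<\delta$ for $N\leq2\kappa$.

With a large parameter $\lambda$, let $e_\lambda(s)=\exp(s^2-\lambda s)$. Off the arcs, define
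$$h(s)=\sum_i\int_{\gamma_i}\frac{e_\lambda(s)}{e_\lambda(\tau)F(\tau)}\,\frac{d\tau}{\tau-s},
\qquad E=e^{Fh}.$$
This is a variant of the pole-pushing used in the theorems of Runge and Weierstrass. The function
$$\frac1{\tau-s}\Big(\frac{F(s)e_\lambda(s)}{F(\tau)e_\lambda(\tau)}-1\Big)$$
is holomorphic in $s\in S$ for each $\tau\in\gamma_i$. Therefore
\begin{equation}\label{eq:E}
E(s)=e^{k(s)}\prod_i\frac{s-\tau_i}{s-s_i(w)},\qquad k\text{ holomorphic on }S.
\end{equation}
Put $\Psi(w)=Z(E-1)/F$, so that
\begin{equation}\label{eq:target}
1+\rho\,\Psi(w)=E.
\end{equation}
The function $\Psi(w)$ is holomorphic on all of $S$. Near the arcs this holds because $F\neq0$ and $ZE$ is holomorphic. Away from them, $\Psi(w)=Zh\,\Phi(Fh)$, with $\Phi(\zeta)=(e^\zeta-1)/\zeta$.

The last formula also shows that $|\Psi(w)|\leq C_\lambda|e^{s^2/2}|$ on $S$. On $W$ we have $|h|\leq Ce^{-\lambda\delta_1}|e^{s^2}|$, and hence
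$$|\Psi(w)|\leq Ce^{-\lambda\delta_1}|e^{s^2/2}|\qquad\text{on }W,$$
with $C$ independent of $w$ and $\lambda$. By the symmetry of the arcs, $\Psi(w)$ commutes with conjugation. So for large $\lambda$, $w\mapsto\Psi(w)|_W$ maps $\mathcal W$ to itself.

This map is continuous. Indeed, by dominated convergence $\bQ(v,A^\flat)$ depends continuously on $w$, locally uniformly on $S$, and hence so do $s_i(w)$, $F$, and $h$. The Schauder--Tychonoff theorem gives a fixed point $w$.

\emph{Step 3: truncation.} The fixed point extends holomorphically to $S$, with Gaussian decay. Moving the contour which defines $v^\sharp$, we see that $v$ and all its derivatives are $O(e^{-2\kappa_2t})$. So $A(s;v)$ converges on $S$, and \eqref{eq:split} holds there.

Let $\mathbf p$ be the projection of $\mathcal H$ onto $\C$. Then $\bQ(v)=\bQ(v,A^\flat)+w\mathbf p$, and \eqref{eq:target} gives
$$\bM:=(1+\bR\bQ(v))^{-1}\bR
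=E^{-1}\big((1+w\rho)\bM^\flat-w\,\bM^\flat\mathbf p\,\bM^\flat\big).$$
At $s_i(w)$, the second order poles in the parentheses cancel, because the residue of $\bM^\flat$ has rank one. Also $E^{-1}$ vanishes there. By \eqref{eq:E}, the only possible poles of $\bM$ in $S$ are the $\tau_i$. Since $(1+\bR\bQ(v))^{-1}=1-\bM\bQ(v)$, the operator $1+\bR\bQ(v)$ is invertible on
$$S'=\{-\kappa_1\leq\re s\leq-\kappa+\tfrac12\}.$$

On $S'$ we have $A(s;v^L)=O(\js^{-\infty})$ uniformly in $L$. Also $\bQ(v^L)\to\bQ(v)$ locally uniformly as $L\to\infty$. By Lemma~\ref{lem:reduced}, $1+\bR\bQ(v^L)$ is invertible outside a compact subset of $S'$ which is independent of $L$. By convergence, it is invertible on that subset for large $L$. Together with Lemma~\ref{lem:stable}, this shows that $\phi'=\phi+\phi_{v^L}$ is $\kappa_1$-clear.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
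Apply Lemma~\ref{lem:real}, and then Lemma~\ref{lem:complex} with $\kappa-\frac1{32}$ in place of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa_0=\max(N,n+3)$, $\kappa_j=\kappa_0+j/16$, and $N_j=\lfloor\kappa_j\rfloor$. The metric $g_0$ has no resonances. So, by the remarks after Lemma~\ref{lem:high}, $\phi_0=\epsilon\phi_*$ is admissible and $\kappa_0$-clear for small $\epsilon$. Proposition~\ref{prop:step} gives admissible $\kappa_j$-clear functions $\phi_j$, equal to $\phi_0$ on $K$, with $\|\phi_{j+1}-\phi_j\|_{N_j}$ as small as we wish.

The operator $1+R_0Q_{\phi_j}$ is invertible on $e^{N_jr/2}L^2$ for $s$ in the compact set
$$D_j=\{n-N_j/2\leq\re s\leq n,\ |\im s|\leq j\}.$$
Hence there is $\epsilon_j'>0$ such that no $\phi\in\Sch$ with $\|\phi-\phi_j\|_{N_j}\leq\epsilon_j'$ has a resonance in $D_j$. We choose the sequence so that
$$\|\phi_{j+1}-\phi_j\|_{N_j}<2^{-j-1}\min(\delta,\epsilon_0',\dots,\epsilon_j').$$
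As $N_j\to\infty$, it converges in $\Sch$ to a function $\phi$ with $\phi=\phi_0$ on $K$ and $\|\phi-\phi_0\|_N<\delta$. This function has no resonance in any $D_j$, and these sets exhaust $\re s\leq n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The scalar curvature of $e^{2\phi}g_0$ is
$$\mathrm{Scal}=e^{-2\phi}\big(-n(n+1)+2n\Delta\phi-n(n-1)|\nabla\phi|^2\big).$$
Let $a(\phi)=\sup|\mathrm{Scal}+n(n+1)|$, which is an isometry invariant. If $\phi_*\neq0$, then $(\Delta+n+1)\phi_*\neq0$. So $a(\epsilon\phi_*)$ is continuous in $\epsilon$, vanishes at $0$, and is positive for small $\epsilon>0$. Apply Theorem~\ref{thm:main} with $N=2$ and with $K$ a neighborhood of $\supp\phi_*$. For $\delta$ small depending on $\epsilon$, we have $a(\phi)=a(\epsilon\phi_*)$. Thus $a$ takes a whole interval of positive values on metrics with no resonances.
\end{proof}

\end{document}
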